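\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
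\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Entropy for a single diagonalizable element]{Symmetry and rigidity of entropy for a single diagonalizable element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let one diagonalizable element $a$ act on an arithmetic quotient of a $\Q$-almost simple group, and assume that the quotient is compact or that $a$ is regular. Consider an ergodic invariant measure which is not carried by an orbit of a proper rational subgroup. We show that its entropy determines the entropy contribution of every $a$-normalized subgroup of the expanding horospherical group. It follows that opposite root groups contribute equally, that the Kaplan--Yorke formula holds when the support is compact, and that only Haar measure has contributions which are positive and additive. No higher rank action is assumed. We also give a formula for general $\Q$-groups.
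\end{abstract}
\maketitle

\section{Introduction}

Let $\mathbf G<\SL_d$ be a connected algebraic group defined over $\Q$, let $G=\mathbf G(\R)$, and let $\Gamma$ be a subgroup of $G\cap\SL(d,\Z)$, not necessarily of finite index. Fix an element $a\in G$ which is diagonalizable with positive eigenvalues, and let it act on $X=G/\Gamma$. Put
\[
U=\{g\in G: a^{-n}ga^n\to1\text{ as }n\to\infty\},
\]
and let $U^-$ be the corresponding group for $a^{-1}$. We assume $U\ne\{1\}$. Lie algebras are denoted by gothic letters. A subgroup $W\le U$ is \emph{admissible} if it is closed, connected and normalized by $a$. In that case we write $J(W)=\log\det(\Ad a|_{\fw})$.

Let $\mu$ be an $a$-invariant and ergodic probability measure on $X$, and let $\mu_x^W$ be its leafwise measures along an admissible group $W$. The \emph{entropy contribution} of $W$ is the almost sure limit
\begin{equation}\label{eq:contribution}
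D_\mu(W)=\lim_{n\to\infty}-\frac1n\log\mu_x^W(a^{-n}\Theta a^n),
\end{equation}
where $\Theta$ is a bounded neighborhood of $1$ in $W$. It satisfies $0\le D_\mu(W)\le J(W)$ and $D_\mu(U)=h_\mu(a)$; see \cite[\S7]{EL10}. Relations among these numbers are at the center of measure rigidity for higher rank actions, where they are obtained from a second element commuting with $a$. A single element has a great many invariant measures. We will nevertheless compute all of their entropy contributions.

We say that $\mu$ is \emph{Zariski dense} if there are no proper $\Q$-subgroup $\mathbf L<\mathbf G$ and $g\in G$ with $a\in g\mathbf L(\R)g^{-1}$ and $\mu(g\mathbf L(\R)\Gamma/\Gamma)=1$. We say that \emph{condition} (H) holds if at least one of the following does:
\begin{itemize}
\item[(H1)] $\mathbf G(\Q)$ contains no nontrivial unipotent element;
\item[(H2)] the centralizer of $a$ in $G$ contains no nontrivial unipotent element.
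\end{itemize}
For semisimple $\mathbf G$, (H1) means that $G/\mathbf G(\Z)$ is compact, and $a$ is then arbitrary. On $\SL(n,\R)/\SL(n,\Z)$, (H2) means that the eigenvalues of $a$ are distinct.

\begin{Theorem}\label{thm:simple}
Assume that $\mathbf G$ is $\Q$-almost simple, that \textup{(H)} holds, and that $\mu$ is Zariski dense. Then for every admissible $W$
\begin{equation}\label{eq:main}
D_\mu(W)=\max\bigl\{0,\ h_\mu(a)-(J(U)-J(W))\bigr\}.
\end{equation}
\end{Theorem}

The inequality $\ge$ holds for every measure, because the directions transverse to $W$ carry entropy at most $J(U)-J(W)$. The theorem says that these directions are filled completely before $W$ receives any entropy. For instance, take $a=\operatorname{diag}(e^{t_1},\dots,e^{t_n})$ with $t_1>\dots>t_n$, acting on $\SL(n,\R)/\SL(n,\Z)$. If the entropy of a Zariski dense measure is smaller than that of Haar measure by $\delta$, then the $(i,j)$ root group contributes exactly $\max\{0,t_i-t_j-\delta\}$.

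In the next three corollaries we keep the assumptions of Theorem~\ref{thm:simple}. For subgroups of $U^-$ the quantities $J$ and $D_\mu$ are defined using $a^{-1}$.

\begin{Corollary}\label{cor:symmetry}
If $W\le U$ and $W^-\le U^-$ are admissible and $J(W)=J(W^-)$, then $D_\mu(W)=D_\mu(W^-)$. In particular, opposite root groups have the same entropy contribution.
\end{Corollary}

Einsiedler and Lindenstrauss \cite{EL18} showed that, for a higher rank action, opposite coarse Lyapunov subgroups contribute equally unless the measure has unipotent invariance. For a single element the coarse Lyapunov subgroups are $U$ and $U^-$, and this symmetry is just the identity $h_\mu(a)=h_\mu(a^{-1})$. Corollary~\ref{cor:symmetry} shows that on arithmetic quotients the finer symmetry is already present in rank one.

\begin{Corollary}\label{cor:KY}
Suppose that $\mu$ has compact support. Let $\lambda_1\le\dots\le\lambda_k$ be the logarithms of the eigenvalues of $\Ad a|_{\fu}$, and let $j\le k$ be maximal with $\lambda_1+\dots+\lambda_j\le h_\mu(a)$. Then the stable and the unstable conditional measures of $\mu$ both have Hausdorff dimension
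\[
j+\frac{h_\mu(a)-\lambda_1-\dots-\lambda_j}{\lambda_{j+1}},
\]
where the fraction is omitted if $j=k$.
\end{Corollary}

This is the value predicted by the Kaplan--Yorke formula \cite{KY}. Following Hochman \cite{Ho}, formulas of this kind have been proved by means of inverse theorems for entropy. Examples are planar self-affine measures \cite{BHR}, stationary measures on the projective plane \cite{LPX}, and ergodic measures on self-similar subsets of the line \cite{JR}. For Bowen--Margulis--Sullivan measures on real hyperbolic manifolds, the analogue of \eqref{eq:main} is due to Dufloux \cite{Du}. Here the group may have any rank, and no independence or Gibbs property is asked of the measure.

\begin{Corollary}\label{cor:rigidity}
Let $W,W_1,W_2$ be nontrivial admissible groups with $\fw=\fw_1\oplus\fw_2$. If
\[
D_\mu(W)=D_\mu(W_1)+D_\mu(W_2)>0,
\]
then $\mu$ is invariant under $U$ and $U^-$. If $\Gamma$ is a lattice, $\mu$ is the Haar measure on a connected component of $X$.
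\end{Corollary}

For a higher rank action, additivity of this kind is supplied by the product structure of Einsiedler and Katok \cite{EK}. Corollary~\ref{cor:rigidity} is thus a counterpart, for a single element, of the positive entropy theorems of \cite{Li,EKL,EL15,EL23}. Its proof uses neither Ratner's theorems nor the low entropy method.

We turn to general $\mathbf G$. An ideal $\fl$ of $\fg$ is \emph{rational} if it is spanned by rational matrices. We then write $W_\fl=\exp(\fw\cap\fl)$.

\begin{Theorem}\label{thm:general}
Assume that \textup{(H)} holds and that $\mu$ is Zariski dense. Then for every admissible $W$
\[
D_\mu(W)=\max_\fl\bigl\{D_\mu(U_\fl)-(J(U_\fl)-J(W_\fl))\bigr\},
\]
the maximum being over the rational ideals of $\fg$.
\end{Theorem}

In this form the density assumption costs nothing. Any ergodic measure becomes Zariski dense if we replace $\mathbf G$ by a smallest $\mathbf L$ as in the definition and $a$ by $g^{-1}ag$, and this replacement preserves (H).

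The main step is to identify the Zariski closure of the leafwise measures, also after conditioning on a factor. For an $a$-invariant $\sigma$-algebra $\cA$, let $\mu_x^{\cA,W}$ denote the leafwise measure at $x$ of the conditional measure $\mu_x^\cA$.

\begin{Theorem}\label{thm:hull}
Assume that \textup{(H)} holds and that $\mu$ is Zariski dense. Let $W$ be admissible and let $\cA$ be $a$-invariant. Then there is a rational ideal $\fl$ such that, for a.e.\ $x$, the measure $\mu_x^{\cA,W}$ is supported on $W_\fl$ and vanishes on every proper algebraic subset of $W_\fl$.
\end{Theorem}

Several ideas in the proof come from earlier work. Playing quantitative recurrence along unipotent leaves against the arithmetic of $\Gamma$, relative to a factor, is the strategy of \cite{EL23} for higher rank actions on forms of $\SL_2^k$. It has its roots in \cite{BL}. Conditioning on a leafwise measure, so that only its invariance group survives, is the key device of \cite{EL18}. We apply this device to a measure on a quotient of a leaf. Such quotient measures appear in \cite{EM,ALOS} when the measure is already smooth along the smaller leaves; we construct them without that assumption. The counting in Lemma~\ref{lem:thin} is in the spirit of the asymptotic product structure of \cite{BPS}.

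Condition (H) is used only in Lemma~\ref{lem:upgrade}, and we do not know whether it can be omitted. Theorem~\ref{thm:singular} removes it for simple groups under an assumption on the measure. Our results say nothing about measures of zero entropy.

\section{Preliminaries on leafwise measures}

Choose an inner product on $\fu$ for which the eigenspaces of $\Ad a$ are orthogonal. Let $\Theta_0$ be the exponential of the open unit ball, and put $\Theta_t=a^{-t}\Theta_0a^t$. These sets are symmetric and decrease with $t$, and $\Theta_t\Theta_t\subset\Theta_{t-O(1)}$. Let $\lambda>0$ be the logarithm of the smallest eigenvalue of $\Ad a|_\fu$. All $\sigma$-algebras are taken countably generated and are identified modulo $\mu$. The group $U$ acts freely on a conull set.

The following standard principle will be used several times.
\begin{itemize}
\item[(R)] If $a$ acts on a vector space diagonalizably with positive eigenvalues, then a measurable $a$-equivariant map from $X$ to a Grassmannian of that space is a.e.\ equal to one $a$-invariant subspace.
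\end{itemize}
Indeed, every orbit in the Grassmannian converges to a fixed point, so Poincar\'e recurrence and ergodicity apply. We also use the \L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR}: if $\phi,\psi$ are continuous semialgebraic functions on a compact semialgebraic set, and $\phi$ vanishes wherever $\psi$ does, then $|\phi|\ll|\psi|^b$ for some $b>0$.

\subsection{Subordinate $\sigma$-algebras}

\begin{Proposition}[{\cite[Prop.~7.44]{EL10}; cf.\ \cite[\S9]{MT}}]
There is a countable generating partition $\eta$ of finite entropy such that $\xi=\bigvee_{n\ge0}a^n\eta$ is subordinate to $U$. That is, for a.e.\ $x$ there is an $r$ with
\begin{equation}\label{eq:plaque}
\Theta_rx\subset[x]_\xi\subset\Theta_{-r}x.
\end{equation}
\end{Proposition}

For admissible $W$, let $\xi^W$ be the $\sigma$-algebra with atoms $[x]_\xi\cap Wx$. Given an invariant $\sigma$-algebra $\cA$, put
\[
\cC^W_n=a^{-n}\xi^W\vee\cA\qquad(n\in\Z).
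\]
Then $\cC_{n+1}^W=\cC_n^W\vee a^{-n-1}\eta$, and $\cC^W_n$ increases to the Borel $\sigma$-algebra. The conditional measure $\mu_x^{\cC_n^W}$ is the image under $u\mapsto ux$ of a normalized restriction of $\mu_x^{\cA,W}$. On a conull set we have $\mu_{ax}^{\cA,W}\propto a\mu_x^{\cA,W}a^{-1}$, and $\mu_{ux}^{\cA,W}\propto\mu_x^{\cA,W}u^{-1}$ for $u\in W$. For these facts see \cite[\S\S6--7]{EL10} and \cite[\S2]{EL18}.

Consecutive visits of a typical orbit to a set of positive measure are $o(n)$ apart near time $n$. Hence \eqref{eq:plaque} and the monotonicity of $a^{-n}\xi$ give
\begin{equation}\label{eq:shape}
\Theta_{n+o(|n|)}x\subset[x]_{a^{-n}\xi}\subset\Theta_{n-o(|n|)}x\qquad(n\to\pm\infty).
\end{equation}
Define $D^\cA(W)=H_\mu(\cC_1^W\mid\cC_0^W)$. By the ergodic theorem and \eqref{eq:shape}, for a.e.\ $x$
\begin{equation}\label{eq:decay}
\mu_x^{\cC_0^W}\bigl([x]_{\cC_n^W}\bigr)=e^{-nD^\cA(W)+o(n)},\qquad
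\mu_x^{\cC_0^W}(\Theta_nx)=e^{-nD^\cA(W)+o(n)}.
\end{equation}
For trivial $\cA$ this recovers \eqref{eq:contribution}. Since $\eta$ generates, $D^\cA(U)=h_\mu(a\mid\cA)$.

\subsection{The Zariski hull of a leafwise measure}
The next lemma is a variant of the results of \cite[\S6]{EK}.

\begin{Lemma}\label{lem:hull}
There is an admissible group $P=P^\cA(W)\le W$ such that, for a.e.\ $x$, the measure $\mu_x^{\cA,W}$ is supported on $P$ and vanishes on every proper algebraic subset of $P$.
\end{Lemma}

\begin{proof}
Let $k$ be the least dimension of an algebraic subset of $W$ of positive $\mu_x^{\cA,W}$-measure. It is a.e.\ constant by ergodicity. Distinct irreducible $k$-dimensional subvarieties meet in null sets, so only countably many have positive measure. For a.e.\ $x$ the identity lies on at most one of these. The set of $x$ for which it lies on exactly one, say $V_x$, is invariant and has positive measure. So this set is conull.

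We have $V_{ax}=aV_xa^{-1}$. The degree in which the ideal of $V_x$ is generated, in exponential coordinates, is therefore a.e.\ constant. Applying (R) to the polynomials of at most this degree which vanish on $V_x$, we see that $V_x$ is a fixed $a$-invariant variety $P$. Since $V_{ux}=V_xu^{-1}$, we have $Pu^{-1}=P$ for a.e.\ $u\in P$. These $u$ are Zariski dense in $P$, so $P$ is a group.

Each atom of $\cC_0^W$ is now covered, up to a null set, by countably many $P$-orbits. Martingale convergence gives $\mu_x^{\cC_n^W}(Px)\to1$. The distribution of this quantity does not depend on $n\in\Z$, so it equals $1$ a.e.\ for all $n$.
\end{proof}

In other words, $P^\cA(W)$ is the smallest admissible $P\le W$ with $\cC_0^P=\cC_0^W$. It follows that $P^\cA(W)$ increases with $W$ and decreases when $\cA$ is enlarged. It also follows that $P^\cA$ and $D^\cA$ take the same values on all admissible groups between $P^\cA(W)$ and $W$.

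\subsection{Nonconcentration near subvarieties}
Let $P=P^\cA(W)$ and $\cC_n=\cC_n^P$. Fix a finite dimensional space $\mathcal F$ of polynomial maps from $P$ to a Euclidean space, invariant under right translations and under conjugation by $a$. Every family of polynomial maps of bounded degree lies in such a space. A \emph{leaf polynomial} is a function $f$ on an orbit $Px$ such that $u\mapsto f(ux)$ belongs to $\mathcal F$. For $y\in Px$ put
\[
\|f\|_{y,t}=\sup_{u\in\Theta_t\cap P}|f(uy)|.
\]
Decomposing into eigenvectors of $a$, we find $\Lambda\ge\lambda$ such that for all $s\ge0$
\begin{equation}\label{eq:scaling}
\|f\|_{y,t+s}\gg e^{-\Lambda s}\|f\|_{y,t},\qquad
\|f-f(y)\|_{y,t+s}\ll e^{-\lambda s}\|f-f(y)\|_{y,t}.
\end{equation}

\begin{Lemma}\label{lem:noncon}
There are $\epsilon_0,\kappa,C>0$ and measurable sets $E_n\subset X$ with the following properties.
\begin{enumerate}
\item For $\beta\in(0,1]$ and a.e.\ $y$, we have $y\in E_n$ and $a^{-n}y\in E_{\lfloor\beta n\rfloor}$ for all large $n$.
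\item Let $s\in\Z$ and $n\ge0$. For a.e.\ $x$ and every leaf polynomial $f$ on $Px$, the set
\[
\{y\in[x]_{\cC_s}: a^sy\in E_n,\ |f(y)|<\epsilon_0\|f\|_{y,s+n}\}
\]
is contained in a union of atoms of $\cC_{s+n}$ of total $\mu_x^{\cC_s}$-measure at most $Ce^{-\kappa n}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By equivariance we may take $s=0$. Let $m_t(y)$ be the supremum of $|f|$ on $[y]_{a^{-t}\xi^P}$. Choose $r$ so that the set $Y_0$ where \eqref{eq:plaque} holds has measure greater than $0.9$. By Lemma~\ref{lem:hull} and compactness of the unit sphere of $\mathcal F$, there are $\epsilon_0>0$ and $Y_1\in\cC_0$ with $\mu(Y_1)>0.9$ such that
\[
\mu_y^{\cC_0}\{|f|\le2\epsilon_0m_0\}\le\tfrac1{16}\qquad\text{for all }y\in Y_1\text{ and }f\ne0.
\]
Let $\ell>2r$ be a large integer. Call $t$ \emph{good for $y$} if $a^ty\in Y_0\cap a^{-\ell}Y_0\cap Y_1$. Let $E_n$ be the set of $y$ for which at least $n/2$ integers $t\in[0,n-\ell]$ are good. The ergodic theorem gives (1).

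Suppose that $|f(y)|<\epsilon_0\|f\|_{y,n}$ and that $t\le n-\ell$ is good. Then $m_t(y)\ge\|f\|_{y,t+r}\ge\|f\|_{y,n}$. By \eqref{eq:scaling}, if $\ell$ was chosen large enough,
\[
m_{t+\ell}(y)\le\|f\|_{y,t+\ell-r}\le|f(y)|+O(e^{-\lambda(\ell-2r)})\|f\|_{y,t+r}\le2\epsilon_0m_t(y).
\]
Thus $y$ lies in $B_t=a^{-t}Y_1\cap\{m_{t+\ell}\le2\epsilon_0m_t\}$. This event is $\cC_{t+\ell}$-measurable, and its conditional probability given $\cC_t$ is at most $1/16$.

A point of the set in (2) therefore lies in $B_t$ for at least $n/(2\ell)$ values $t\in[0,n-\ell]$ in one residue class modulo $\ell$. This condition is $\cC_n$-measurable and has probability at most $\ell\,2^{n/\ell}16^{-n/(2\ell)}=\ell\,2^{-n/\ell}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:hull} for the horospherical group}

\begin{Proposition}\label{prop:U}
Assume that \textup{(H)} holds and that $\mu$ is Zariski dense. For every invariant $\cA$ there is a rational ideal $\fl$ with $P^\cA(U)=U_\fl$.
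\end{Proposition}

Fix $\cA$, and write $h=h_\mu(a\mid\cA)$, $P^+=P^\cA(U)$, $P^-=P^\cA(U^-)$ and $\cC_n=\cC_n^{P^+}$. We first show that the measures $\mu_x^\cA$ have dimension zero transverse to the orbits of a group $M$ whose horospherical parts are $P^\pm$. Recurrence then produces elements of $\Gamma$ extremely close to a conjugate of $M$. Finally we pass from these approximations to an exact rational subalgebra. The hypotheses of the proposition enter only in the last step.

All polynomials below have bounded degree. We fix the spaces $\mathcal F$ on $P^\pm$ in advance, large enough to contain them.

\subsection{Transverse dimension}
Let $Q=Z_G(a)U^-$, let $V^+$ be the Zariski closure of $QP^+$ in $G$, and put
\[
M^+=\{g\in G:V^+g=V^+\}.
\]
This is an algebraic group containing all $a^t$. Since $Q(M^+\cap U)\subset V^+$ and $P^+\le M^+$, comparing dimensions gives $\fm^+\cap\fu=\fp^+$. Define $M^-$ in the same way for $a^{-1}$, and set $M=M^+\cap M^-$.

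Choose $x_0=g_0\Gamma\in\supp\mu$ and a small symmetric neighborhood $O$ of $1$ in $G$. We require $g\mapsto gx_0$ to be injective on $O^2$. We also require $O^2$ to lie in a product of compact subsets of $Q$ and $U$, and likewise for $a^{-1}$. On $\Omega=Ox_0$ define $s(gx_0)=gg_0$. Fix $t_0$ with $\Theta_{t_0}\subset O$. If $u\in\Theta_{t_0}$ and $x,ux\in\Omega$, then $s(ux)=us(x)$.

We use a partition of the type introduced by Ma\~n\'e \cite{Ma}. For $x\in\Omega$, let $r(x)$ be the first return time to $\Omega$ and let $c(x)=s(a^{r(x)}x)^{-1}a^{r(x)}s(x)\in\Gamma$. Let $\zeta$ consist of $X\setminus\Omega$ and the level sets of $(r,c)$. The function $r$ is integrable and $c$ is an integer matrix of norm $e^{O(r)}$, so $\zeta$ has finite entropy. The atom of $\zeta_m=\bigvee_{t=0}^ma^{-t}\zeta$ containing a point will be called its \emph{$m$-name}. The relative Shannon--McMillan--Breiman theorem gives
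\begin{equation}\label{eq:SMB}
\mu_y^\cA([y]_{\zeta_m})\ge e^{-mh-o(m)}.
\end{equation}
Suppose $y,y'\in\Omega$ have the same $m$-name. At each return time $t\le m$ we have $a^ts(y')s(y)^{-1}a^{-t}=s(a^ty')s(a^ty)^{-1}\in O^2$. Conjugation by $a^t$, $t\ge0$, keeps compact subsets of $Q$ bounded. Taking the last return time, we obtain for typical $y$
\begin{equation}\label{eq:bowen}
s(y')s(y)^{-1}=q\theta,\qquad q\in Q\text{ bounded},\quad\theta\in\Theta_{m-o(m)}.
\end{equation}

Now fix a typical conditional measure $\nu=\mu_z^\cA$ with $\nu(\Omega)>0$. By Egorov's theorem there is $K_0\subset\Omega$ with $\nu(K_0)>0$ on which the following hold uniformly, for both $a$ and $a^{-1}$: the estimates \eqref{eq:shape}, \eqref{eq:decay}, \eqref{eq:SMB}, \eqref{eq:bowen}, and Lemma~\ref{lem:noncon}(1) with $\beta=\lambda/(4\Lambda)$. For $\nu$-a.e.\ $x\in K_0$ we have $\mu_x^{\cC_0}(K_0\cap\Theta_{t_0}x)>0$. Choose $c_0>0$ and a set $K\subset K_0$ of typical points, with $\nu(K)>0$, on which this quantity and its analogue for $a^{-1}$ exceed $c_0$.

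\begin{Lemma}\label{lem:thin}
The image of $s(K)$ in $M\backslash G$ can be covered by $e^{o(n)}$ sets of diameter $e^{-n}$. Moreover, $P^+$ and $P^-$ are contained in $M$.
\end{Lemma}

\begin{proof}
We first prove the covering statement for $M^+$. Let $0<\delta<\kappa$. Suppose that for some large $n$ there are $k=\lceil e^{\delta n}\rceil$ points $x_1,\dots,x_k\in K$ whose images in $M^+\backslash G$ are $e^{-n}$-separated. Let $K_i=K_0\cap(\Theta_{t_0}\cap P^+)x_i$, and let $\sigma_i$ be the restriction of $\mu_{x_i}^{\cC_0}$ to $K_i$. Its mass exceeds $c_0$. Put $m=C_1n$, with $C_1$ a large integer to be chosen.

By \eqref{eq:SMB}, the points of $K_0$ have at most $e^{mh+o(m)}$ different $m$-names. For two points of $K_i$ with the same $m$-name, \eqref{eq:bowen} holds with $q=1$. By \eqref{eq:decay}, each $m$-name therefore has $\sigma_i$-measure at most $e^{-mh+o(m)}$.

We claim that, for $i\ne j$, the points of $K_i$ sharing an $m$-name with a point of $K_j$ have $\sigma_i$-measure at most $Ce^{-\kappa n}$. Let $\Phi$ be a polynomial map with zero set $V^+$, let $g=s(x_i)s(x_j)^{-1}$, and put $f(ux_i)=\Phi(ug)$ for $u\in P^+$. The variety $V^+$ is left $Q$-invariant. Hence $u\mapsto\Phi(ug)$ vanishes on all of $P^+$ only if $V^+g\subset V^+$, that is, only if $g\in M^+$. The \L ojasiewicz inequality and \eqref{eq:scaling} give
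\[
\|f\|_{y,n}\ge e^{-C_2n}\qquad(y\in K_i),
\]
with $C_2$ independent of $C_1$. If $y=ux_i$ has the same $m$-name as $u_1x_j\in K_j$, then $ug=q\theta u_1$ by \eqref{eq:bowen}. As $qu_1\in V^+$, we get $|f(y)|\le e^{-\lambda m+o(m)}$. For $C_1>C_2/\lambda$ the claim follows from Lemma~\ref{lem:noncon}.

Since $kCe^{-\kappa n}\to0$, a part of $K_i$ of $\sigma_i$-measure at least $c_0/2$ has names which occur in no other $K_j$. There are at least $e^{mh-o(m)}$ such names for each $i$. Hence $k\le e^{o(m)}=e^{o(n)}$, a contradiction for large $n$. As $\delta$ is arbitrary, the covering statement holds for $M^+$. By symmetry it holds for $M^-$. The map $M\backslash G\to M^+\backslash G\times M^-\backslash G$ is an injective immersion, hence bi-Lipschitz on compact sets. So the statement holds for $M$.

Suppose $P^+\not\subset M$, and let $\Psi$ be a polynomial vanishing on $M$ but not on $P^+$. Take a typical $x\in K$, so that $\mu_x^{\cC_0}(K\cap\Theta_{t_0}x)>0$. For each $n$, one of the covering sets cuts out a subset of $K\cap(\Theta_{t_0}\cap P^+)x$ of measure $e^{-o(n)}$. Let $u_1x$ be a point of this subset, and put $f(ux)=\Psi(uu_1^{-1})$. At every point $y$ of the subset, $|f(y)|\ll e^{-n}$ and $\|f\|_{y,0}\gg1$. By \eqref{eq:scaling} and Lemma~\ref{lem:noncon}, applied with $\lfloor n/(2\Lambda)\rfloor$ in place of $n$, the subset has exponentially small measure. This contradiction shows $P^+\subset M$, and $P^-$ is treated in the same way.
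\end{proof}

Let $\fn$ be the normalizer of $\fm$ in $\fg$, and let $\fh$ be the Lie algebra generated by $\fp^+$ and $\fp^-$. Both are algebraic. Since $\log a\in\fm$, an eigenvector of $\ad(\log a)$ in $\fn$ with nonzero eigenvalue lies in $\fm$. By Lemma~\ref{lem:thin}, therefore,
\begin{equation}\label{eq:n}
\fn=\fp^-\oplus\fn^0\oplus\fp^+,
\end{equation}
where $\fn^0$ is the centralizer of $a$ in $\fn$. In particular $\fh$ is an ideal of $\fn$.

\subsection{Approximation by rational subalgebras}
Let $\fs=\mathfrak{sl}(d,\R)$. A point $x=g\Gamma$ determines the lattice $\Ad(g)\mathfrak{sl}(d,\Z)$ in $\fs$, and hence lattices in $\fg$ and $\End(\fs)$. The words \emph{$x$-integral} and \emph{$x$-rational} refer to these lattices. For $x\in K$ the lattices range over a relatively compact family. The height $\hgt(V)$ of an $x$-rational subspace $V$ is the least $H\ge2$ such that $V$ is spanned by $x$-integral vectors of norm at most $H$.

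We use the following consequences of Cramer's rule. A subspace of height $H$ is the kernel of an integral map of norm $H^{O(1)}$. Its unit vectors are combinations of the spanning vectors with coefficients of size $H^{O(1)}$. If $A$ is an integral map of norm at most $H$, where $H\ge2$, then
\begin{equation}\label{eq:cramer}
\hgt(\ker A)\le H^{O(1)},\qquad\dist(w,\ker A)\le H^{O(1)}\|Aw\|.
\end{equation}
For subspaces $V,V'$, let $\gap(V,V')$ be the largest distance from a point of the unit ball of $V$ to $V'$. For a subalgebra $\fl\subset\fg$ put
\[
\err(\fl)=\gap(\fh,\fl)+\gap(\fl,\fn).
\]
Our aim is to find an $x$-rational $\fl$ with $\err(\fl)=0$.

\begin{Lemma}\label{lem:approx}
For $\nu$-a.e.\ $x\in K$ and all large $T$ there is an $x$-rational algebraic subalgebra $\fl_T\subset\fg$ such that
\[
\log\hgt(\fl_T)=o(T),\qquad\gap(\fl_T,\fn)\le e^{-T},\qquad\gap(\fh,\fl_T)\le\hgt(\fl_T)^{-B(T)},
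\]
where $B(T)\to\infty$ as $T\to\infty$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:thin}, if $\omega(n)\to\infty$ slowly enough, $K$ can be partitioned into $N_n=e^{o(n)}$ measurable pieces whose images in $M\backslash G$ have diameter at most $e^{-\omega(n)n}$. Let $K(x,n)$ be the piece containing $x$. The set of $x\in K$ with $\mu_x^{\cC_{-n}}(K(x,n))<n^{-2}N_n^{-1}$ has $\nu$-measure at most $n^{-2}$. By Borel--Cantelli, for $\nu$-a.e.\ $x\in K$
\begin{equation}\label{eq:returns}
\mu_x^{\cC_{-n}}(K(x,n))\ge e^{-o(n)},
\end{equation}
and the same holds for $a^{-1}$. Fix such an $x$. Put
\[
R_n^+=\{u\in P^+:ux\in K(x,n)\cap[x]_{\cC_{-n}}\},
\]
and define $R_n^-\subset P^-$ similarly. For $u\in R_n^\pm$ let $g_u=s(ux)s(x)^{-1}$ and $\gamma_u=g_u^{-1}u$. The element $g_u$ is bounded and lies within $O(e^{-\omega(n)n})$ of $M$, while $u\in M$ has norm $e^{O(n)}$. Since $\gamma_ux=x$, the map $\Ad\gamma_u\in\End(\fs)$ and its inverse are $x$-integral. It has norm $e^{O(n)}$ and lies within $e^{-\omega(n)n+O(n)}$ of the associative algebra
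\[
\cM=\{A\in\End(\fs):A\fm\subset\fm\}.
\]

\emph{Choice of scale.} Let $p=\dim\End(\fs)$. Let the integer $R=R(T)$ tend to infinity slowly, and put $n_i=R^i\lceil T/R^{p+1}\rceil$ for $0\le i\le p$. If $R$ grows slowly enough, then $n_i\to\infty$, $n_i=o(T)$ and $\omega(n_i)n_i/T\to\infty$. Let $\cE_i$ be the unital algebra generated by the $\Ad\gamma_u$ with $u\in R_{n_j}^\pm$ and $j\le i$. For some $i<p$ we have $\cE_i=\cE_{i+1}$. Write $\cE=\cE_i$, $k=n_i$ and $n=n_{i+1}=Rk$.

The algebra $\cE$ is spanned by products of at most $p$ generators of $\cE_i$. Hence for large $T$
\begin{equation}\label{eq:E}
\hgt(\cE)\le e^{O(k)},\qquad\gap(\cE,\cM)\le e^{-2T}.
\end{equation}

\emph{The algebra $\cE$ nearly contains $\ad\fh$.} Let $G$ act on $\End(\fs)$ by left multiplication with $\Ad g$, and let $v\in\bigwedge^{\dim\cE}\End(\fs)$ be a unit vector representing $\cE$. For $u\in R_n^+$ we have $\Ad\gamma_u\in\cE$. So $\gamma_u$ preserves both $\cE$ and its lattice of $x$-integral elements, and $\gamma_uv=\pm v$. Thus the leaf polynomial $f(ux)=uv$ satisfies $|f(ux)|=|g_uv|=O(1)$ for $u\in R_n^+$.

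Suppose that $\|f-v\|_{x,0}>e^{-\lambda n/2}$. Then $\|f\|_{x,-n}\gg e^{\lambda n/2}$ by \eqref{eq:scaling}. For $y\in R_n^+x$, \eqref{eq:shape} gives $\|f\|_{y,-n-o(n)}\ge\|f\|_{x,-n}$. With $\beta=\lambda/(4\Lambda)$ it follows that
\[
\|f\|_{y,-n+\lfloor\beta n\rfloor}\ge e^{\lambda n/4-o(n)}.
\]
By Lemma~\ref{lem:noncon} with $s=-n$, the set $R_n^+x$ has exponentially small $\mu_x^{\cC_{-n}}$-measure. This contradicts \eqref{eq:returns}.

Hence $|uv-v|\le e^{-\lambda n/2}$ for all $u\in\Theta_0\cap P^+$. Since $\cE$ contains the identity, each such $\Ad u$ is within $O(e^{-\lambda n/2})$ of $\cE$. The linear span of these maps contains $\ad\fp^+$. The same argument applies to $\fp^-$, after decreasing $\lambda$ if necessary. As $\cE$ is closed under brackets, $\gap(\ad\fh,\cE)\ll e^{-\lambda Rk/2}$.

Now let $\fl_T=\{Y\in\fg:\ad Y\in\cE\}$. It is $x$-rational, and it is the Lie algebra of the algebraic group $\{g\in G:\Ad g\in\cE\}$. By \eqref{eq:cramer}, $\hgt(\fl_T)\le e^{O(k)}$ and $\gap(\fh,\fl_T)\le e^{-\lambda Rk/2+O(k)}$. Finally $\fn=\{Y\in\fg:\ad Y\in\cM\}$, so \eqref{eq:E} gives $\gap(\fl_T,\fn)\ll e^{-2T}$.
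\end{proof}

\subsection{From approximate to exact}
Good rational approximations at all scales do not in general force a subspace to contain a rational one, as Khintchine's singular linear forms show. The next lemma supplies the extra information that we need: the precision of the inclusion $\fl\subset\fn$ is inherited by the inclusion $\fh\subset\fl$.

\begin{Lemma}\label{lem:upgrade}
Assume \textup{(H)}. There are $B>0$ and $b\in(0,1)$ with the following property. If $x\in K$ and $\fl$ is an $x$-rational algebraic subalgebra with $\err(\fl)\le\hgt(\fl)^{-B}$, then $\err(\fl)\le\gap(\fl,\fn)^b$.
\end{Lemma}

\begin{proof}
Write $\epsilon=\gap(\fh,\fl)$ and $\delta=\gap(\fl,\fn)$. Both are small when $B$ is large. The algebraic Lie algebra $\fh$ is generated by nilpotent matrices, so its radical $\fr$ consists of nilpotent matrices, and $\fh=[\fh,\fh]+\fr$. Fix a basis of $\fh$ in which each vector is either a bracket of two elements of $\fh$ or an element of $\fr$. For each basis vector $Y$ we will find $Y'\in\fl$, close to $Y$ when $B$ is large, such that
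\begin{equation}\label{eq:better}
\dist(Y',\fh)\ll\epsilon^2+\delta^{b'}
\end{equation}
with a fixed $b'\in(0,1]$. The vectors $Y'$ then span a subspace of $\fl$ of the same dimension as $\fh$, at distance $O(\epsilon^2+\delta^{b'})$ from $\fh$. So $\epsilon\ll\epsilon^2+\delta^{b'}$, and the lemma follows with $b=b'/2$.

Suppose $Y=[Y_1,Y_2]$ with $Y_i\in\fh$. Choose $Y_i'\in\fl$ within $O(\epsilon)$ of $Y_i$. Then $Y_i'=Y_i+Z_i+O(\delta)$ with $Z_i\in\fn$ and $\|Z_i\|\ll\epsilon+\delta$. Since $[\fh,\fn]\subset\fh$, the vector $Y'=[Y_1',Y_2']$ satisfies \eqref{eq:better}.

Suppose $Y\in\fr$. As $\fr$ is an ideal of $\fn$ consisting of nilpotent matrices, $\tr(YZ)=0$ for all $Z\in\fn$. Consider
\[
\fl_0=\{Z\in\fl:\tr(ZZ')=0\text{ for all }Z'\in\fl\}.
\]
By \eqref{eq:cramer} there is $Y'\in\fl_0$ with $\|Y'-Y\|\le\hgt(\fl)^{O(1)}\err(\fl)$. The subspace $\fl_0$ is $x$-rational. It consists of nilpotent matrices, because $\fl$ is algebraic. (If $Z\in\fl$ has eigenvalues $z_i$, then $\fl\otimes\mathbb C$ contains a matrix $Z'$ with $\tr(ZZ')=\sum|z_i|^2$.)

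Under (H1) we get $\fl_0=0$. This is impossible for large $B$, so the case $Y\in\fr$ does not occur.

Under (H2), every nilpotent element of $\fn$ lies in $\fh$. Indeed, $\fn^0$ consists of semisimple elements and maps onto $\fn/\fh$ by \eqref{eq:n}, and this quotient map respects Jordan decompositions. Apply the \L ojasiewicz inequality to $\dist(\cdot,\fh)$ and $\dist(\cdot,\fn)$ on a closed ball in the nilpotent cone of $\fg$. It gives $\dist(Y',\fh)\ll\dist(Y',\fn)^{b'}\ll\delta^{b'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:U}]
Let $x$ be as in Lemma~\ref{lem:approx}. In this paragraph and the next, all subalgebras are $x$-rational and algebraic. Let $k$ be the least integer such that, for every $B'$, some subalgebra $\fj$ of dimension $k$ has $\err(\fj)\le\hgt(\fj)^{-B'}$. Lemma~\ref{lem:approx} shows that $k$ exists. Take such subalgebras $\fj$ with $B'\to\infty$. We claim that $\err(\fj)=0$ for one of them.

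Otherwise write $\err(\fj)=e^{-S}$. Then $S\to\infty$ and $\log\hgt(\fj)=o(S)$. Let $T=2S/b$. Lemmas~\ref{lem:approx} and~\ref{lem:upgrade} give $\log\hgt(\fl_T)=o(S)$ and $\err(\fl_T)\le e^{-2S}$. By \eqref{eq:cramer},
\[
\log\hgt(\fj\cap\fl_T)=o(S),\qquad\err(\fj\cap\fl_T)\le e^{-S+o(S)}.
\]
For large $B'$, the minimality of $k$ forces $\fj\subset\fl_T$. Then $\gap(\fj,\fn)\le e^{-T}$, and Lemma~\ref{lem:upgrade} gives $\err(\fj)\le e^{-2S}$. This contradiction proves the claim.

For $x\in X$ let $\fl_x$ be the largest $x$-rational subspace of $\fn$. We have shown that $\fh\subset\fl_x$ on a set of positive $\mu$-measure. The map $x\mapsto\fl_x$ is equivariant, so by (R) it is a.e.\ equal to an $a$-invariant subspace $\fl$, and $\fh\subset\fl\subset\fn$.

Thus $\mu$ is carried by the countably many invariant sets $\{g\Gamma:\Ad(g)\fl'=\fl\}$, where $\fl'$ runs over the rational subspaces of $\fg$. By ergodicity one of them has full measure. It has the form $g\mathbf L(\R)\Gamma/\Gamma$, where $\mathbf L$ is the stabilizer of $\fl'$ in $\mathbf G$, and $a\in g\mathbf L(\R)g^{-1}$. Since $\mu$ is Zariski dense, $\mathbf L=\mathbf G$. Hence $\fl=\fl'$ is a rational ideal. By \eqref{eq:n}, $\fu\cap\fl=\fp^+$.
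\end{proof}

\section{Proof of Theorems~\ref{thm:general} and~\ref{thm:hull}}\label{sec:general}

Define the \emph{deficit} of an admissible group by
\[
\df^\cA(W)=J(W)-D^\cA(W).
\]
The two results in \S\S\ref{sec:transverse}--\ref{sec:quotient} hold for every ergodic $\mu$ and use no arithmetic.

\subsection{Transverse entropy}\label{sec:transverse}
Part (1) of the next lemma is an inequality of Ledrappier--Young type \cite{LY}. Part (2) plays the role that the high entropy method of \cite{EK} has in higher rank.

\begin{Lemma}\label{lem:transverse}
Let $W\lhd N$ be admissible groups and let $\cA$ be invariant. Then
\begin{enumerate}
\item $\df^\cA(W)\le\df^\cA(N)$;
\item $P^\cA(N)$ normalizes $P^\cA(W)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\cC_n=\cC_n^N$ and $\Delta=D^\cA(N)-D^\cA(W)$. We denote mutual information by $I$, and use a bar for images in $\bar N=N/W$. Choose measurably a base point $o(x)\in[x]_{\xi^N}$ depending only on the atom, and put $o_m(x)=a^{-m}o(a^mx)$. Writing $x=u\,o(x)$ and $o_m(x)=u_mo(x)$, let $F=\bar u$ and $F_m=\bar u_m$. Then $\cC_0$ and $F$ together generate $\cC_0^W$, so
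\begin{equation}\label{eq:info}
I(\cC_m;F\mid\cC_0)=m\Delta.
\end{equation}
Also $F_m$ is $\cC_m$-measurable. The probability that $F_m\in\bar\Theta_{m-r}F$ does not depend on $m$, and tends to $1$ as $r\to\infty$. Here $\bar\Theta_t$ is the image of $\Theta_t\cap N$.

Take a Borel partition $\mathcal D$ of $\bar N$ into cells of bounded diameter, each containing a unit ball, for a right invariant Riemannian metric. Let $Y_m$ be the cell of $\mathcal D_m=a^{-m}\mathcal Da^m$ containing $F_m$. We claim that
\begin{equation}\label{eq:Y}
\begin{gathered}
H(Y_m\mid F,\cC_0)=o(m),\\
m\Delta-o(m)\le H(Y_m\mid\cC_0)\le m(J(N)-J(W))+o(m).
\end{gathered}
\end{equation}

For the upper bounds, recall that $\cC_m$ is obtained from $\cC_0$ by adjoining $m$ translates of $\eta$, and that $H(\eta)<\infty$. An exceptional event of probability $\epsilon$ therefore contributes at most $\log2+m\psi(\epsilon)$ to these entropies, where $\psi(\epsilon)\to0$ as $\epsilon\to0$. Outside such an event, $Y_m$ takes $O_\epsilon(1)$ values once $F$ is known. Outside such an event $F_m$ also lies in a fixed bounded set, which meets $O_\epsilon(e^{m(J(N)-J(W))})$ cells. This proves both upper bounds.

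For the lower bound, fix $\ell$. The cells $Y_k$ shrink to $F$ in probability as $k\to\infty$. By \eqref{eq:info} and lower semicontinuity of mutual information, $\phi(k)=I(\cC_\ell;Y_k\mid\cC_0)$ satisfies $\liminf\phi(k)\ge\ell\Delta$. For $t\le m$, the variable $Y_{m-t}\circ a^t$ records the cell of $\mathcal D_m$ containing $F_mF_t^{-1}$. Given $\cC_t$, it and $Y_m$ determine each other up to boundedly many possibilities. Hence
\[
H(Y_m\mid\cC_0)\ge\sum_{0\le j<\lfloor m/\ell\rfloor}I(\cC_{(j+1)\ell};Y_m\mid\cC_{j\ell})\ge\sum_{0\le j<\lfloor m/\ell\rfloor}\bigl(\phi(m-j\ell)-O(1)\bigr).
\]
Letting first $m$ and then $\ell$ tend to infinity completes the proof of \eqref{eq:Y}. Part (1) follows.

For (2), let $x$ and $x'$ be conditionally independent samples of $\mu$ given $\cC_m$, and put $F'=F(x')$. The two points have the same $Y_m$. By \eqref{eq:Y},
\[
I(F;F'\mid\cC_0)\ge H(Y_m\mid\cC_0)-2H(Y_m\mid F,\cC_0)\ge m\Delta-o(m).
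\]
Conditional independence and \eqref{eq:info} now give
\[
I(\cC_m;F'\mid F,\cC_0)=I(\cC_m;F'\mid\cC_0)-I(F;F'\mid\cC_0)=o(m).
\]
We restate this after applying $a^m$. Let $x$ and $x'=vx$ be conditionally independent given $\cC_0$, and let $\Xi_m,\Xi_m'$ be their atoms in $\cC_{-m}^W$. Then
\begin{equation}\label{eq:small}
I(\cC_0;\Xi_m'\mid\Xi_m)=o(m).
\end{equation}

Let $P=P^\cA(W)$, so that $\cC_{-m}^W=\cC_{-m}^P$, and suppose that $P^\cA(N)$ does not normalize $P$. By Lemma~\ref{lem:hull}, almost surely $v$ does not normalize $P$. Choose a polynomial map $\Phi$ on $N$ whose fibers are the cosets $uP$. Define a leaf polynomial $f$ on $Px$ by $f(y)=\Phi(u)$, where $y=ux'$. It depends only on the orbits $Px$ and $Px'$, hence only on $\Xi_m$ and $\Xi_m'$. It is not constant, because $Pv^{-1}\not\subset v^{-1}P$.

Put $n=\lfloor m/2\rfloor$. Since $f$ is unbounded, with probability tending to $1$ we have $|f(x)|<\epsilon_0\|f\|_{x,-m+n}$ and $a^{-m}x\in E_n$. So $x$ lies, with probability tending to $1$, in the union of atoms attached to $f$ by Lemma~\ref{lem:noncon} with $s=-m$. This event is determined by $\Xi_m$, $\Xi_m'$ and $\cC_0$. If $\cC_0$ and $\Xi_m'$ were independent given $\Xi_m$, its probability would be at most $Ce^{-\kappa n}$. Comparing the two laws on this event gives
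\[
I(\cC_0;\Xi_m'\mid\Xi_m)\ge(1-o(1))\kappa n-O(1),
\]
which contradicts \eqref{eq:small}.
\end{proof}

Any two admissible groups $W\le N$ are joined by a chain of admissible groups, each normal in the next, obtained by taking successive normalizers in $N$. Hence
\begin{equation}\label{eq:monotone}
\df^\cA(W)\le\df^\cA(N)\qquad\text{whenever }W\le N.
\end{equation}

\subsection{Conditioning on a quotient measure}\label{sec:quotient}

\begin{Proposition}\label{prop:quotient}
Let $W\lhd N$ be admissible groups and let $\cA$ be invariant. There are an invariant $\sigma$-algebra $\cA'\supset\cA$ and an admissible group $S$, with $W\le S\le N$, such that
\begin{enumerate}
\item $\xi^W\vee\cA'=\xi^W\vee\cA$, and hence $P^{\cA'}(W)=P^\cA(W)$ and $D^{\cA'}(W)=D^\cA(W)$;
\item $P^{\cA'}(N)\le S$;
\item $\df^\cA(S)=\df^\cA(W)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The pair $(\cA,N)$ satisfies (1) and (2). Among all pairs $(\cA',S)$ satisfying (1) and (2), choose one with $\dim S$ minimal. We show that it satisfies (3). In this proof the $\sigma$-algebras $\cC_n=\cC_n^S$ and $\cC_n^W$ are formed with $\cA'$. Put $\bar S=S/W$ and $\bar J=J(S)-J(W)$, and let $\bar\Theta_t$ be the image of $\Theta_t\cap S$. Let $\nu_{n,x}$ be the image of $\mu_x^{\cC_{-n}}$ under $ux\mapsto\bar u\in\bar S$.

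\emph{Step 1: for a.e.\ $x$, suitable multiples of $\nu_{n,x}$ converge vaguely to a nonzero Radon measure $\tau_x$.} Let $\rho$ be a continuous positive probability density on $\bar S$, and equip $X\times\bar S$ with the measure $d\mu(x)\rho(z)\,dz$. Let $\mathcal R_n$ be the $\sigma$-algebra whose atom at $(x,z)$ is
\[
\{(ux,z\bar u^{-1}):u\in S,\ ux\in[x]_{\cC_{-n}}\}.
\]
These $\sigma$-algebras decrease with $n$. Given $\mathcal R_n$, the law of the second coordinate is the normalized image of $\rho(z\bar u^{-1})\,d\nu_{n,x}(\bar u)$ under $\bar u\mapsto z\bar u^{-1}$. By the decreasing martingale theorem these laws converge weakly, almost surely, to a probability measure. For a.e.\ $x$, choose one $z$ for which they converge and divide by $\rho$. This proves the assertion.

The measure $\tau_x$ is unique up to a scalar. On a conull set it satisfies
\begin{equation}\label{eq:tau}
\tau_{ax}\propto a\tau_xa^{-1},\qquad\tau_{ux}\propto\tau_x\bar u^{-1}\quad\text{if }ux\in[x]_{\cC_0}.
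\end{equation}

\emph{Step 2: $\tau_x$ is a Haar measure.} Let $L_x=\{g\in\bar S:\tau_xg\propto\tau_x\}$. This is a closed subgroup, and $L_{ax}=aL_xa^{-1}$. By (R), its identity component is a fixed $a$-normalized group $L$. The supremum $t(x)$ of those $t$ for which $\bar\Theta_t$ meets $L_x\setminus L$ is less than $+\infty$, and $t(ax)=t(x)-1$. Poincar\'e recurrence forces $t(x)=-\infty$. So $L_x=L$.

Let $\cA''$ be generated by $\cA'$ and the proportionality class of $\tau_x$. By \eqref{eq:tau} it is invariant. It satisfies (1), because the class of $\tau_x$ is constant on the atoms of $\cC_0^W$. If $x$ and $ux$ are typical points in one atom of $\xi^S\vee\cA''$, then $\bar u\in L$ by \eqref{eq:tau}. Hence $P^{\cA''}(N)=P^{\cA''}(S)$ lies in the preimage of $L$ in $S$. By the minimality of $S$ we get $L=\bar S$.

Thus $\tau_xg=\chi_x(g)\tau_x$ for a continuous positive character $\chi_x$ of $\bar S$. Its differential is an equivariant function of $x$, with values in a vector space that $a$ contracts. By Poincar\'e recurrence it vanishes.

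\emph{Step 3: entropy.} Put $\phi_j(x)=\log\bigl(\nu_{j,x}(\bar\Theta_0)/\nu_{j,x}(\bar\Theta_1)\bigr)\ge0$. By Steps 1 and 2, $\phi_j\to\bar J$ a.e. By equivariance, $\phi_j(a^jx)=\log\bigl(\nu_{0,x}(\bar\Theta_j)/\nu_{0,x}(\bar\Theta_{j+1})\bigr)$. Applying the ergodic theorem to $\inf_{j\ge j_0}\phi_j$ and letting $j_0\to\infty$, we find
\[
\nu_{0,x}(\bar\Theta_m)\le\exp\Bigl(-\sum_{j<m}\phi_j(a^jx)\Bigr)\le e^{-m\bar J+o(m)}.
\]
Let $K$ be a set of positive measure on which \eqref{eq:decay} holds uniformly for $W$. For a.e.\ $x\in K$ we have $\mu_x^{\cC_m}(K)\to1$. By \eqref{eq:shape}, only those atoms of $\cC_0^W$ which lie over $\bar\Theta_{m-o(m)}$ can meet $[x]_{\cC_m}$. Disintegrating over these atoms gives
\[
e^{-mD^{\cA'}(S)+o(m)}=\mu_x^{\cC_0}\bigl(K\cap[x]_{\cC_m}\bigr)\le\nu_{0,x}(\bar\Theta_{m-o(m)})\,e^{-mD^{\cA'}(W)+o(m)}.
\]
Therefore $D^\cA(S)\ge D^{\cA'}(S)\ge D^\cA(W)+\bar J$. Together with \eqref{eq:monotone} this is (3).
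\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
By Lemma~\ref{lem:hull} we must show that $P^\cA(W)=W_\fl$ for some rational ideal $\fl$. We use descending induction on $\dim W$, for all $\cA$ at once. The case $W=U$ is Proposition~\ref{prop:U}.

Let $W\ne U$, and let $N$ be its normalizer in $U$. This group is admissible and strictly larger than $W$. Put $P=P^\cA(W)$ and $N_1=P^\cA(N)$. By Lemma~\ref{lem:transverse}(2), $P\lhd N_1$. Apply Proposition~\ref{prop:quotient} to this pair, obtaining $\cA'$ and $S$. By induction $P^{\cA'}(N)=N_\fl$ for some rational ideal $\fl$. Then
\[
P=P^{\cA'}(P)\le P^{\cA'}(N)=N_\fl,\qquad N_\fl=P^{\cA'}(N_1)\le S.
\]
So $P\le W_\fl\le S$. Since $\df^\cA(P)=\df^\cA(S)$, \eqref{eq:monotone} gives $\df^\cA(W_\fl)=\df^\cA(P)$. On the other hand $D^\cA(W_\fl)=D^\cA(P)$, because $P\le W_\fl\le W$. Hence $J(W_\fl)=J(P)$, and $W_\fl=P$.
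\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We take $\cA$ trivial and omit it from the notation. For every rational ideal $\fl$, \eqref{eq:monotone} gives
\begin{equation}\label{eq:lower}
D_\mu(W)\ge D_\mu(W_\fl)\ge J(W_\fl)-\df(U_\fl).
\end{equation}
We must find $\fl$ for which both inequalities are equalities. Let $\fl$ be the smallest rational ideal containing the Lie algebra of $P(W)$. Then $P(W_\fl)=P(W)$ and $D_\mu(W_\fl)=D_\mu(W)$.

Choose a chain $W_\fl=W_0\lhd W_1\lhd\dots\lhd W_k=U_\fl$ of admissible groups. Apply Proposition~\ref{prop:quotient} to $W_i\lhd W_{i+1}$, obtaining $\cA'$ and $S$. By Theorem~\ref{thm:hull} there is a rational ideal $\fl'$ with
\[
P(W)\le P(W_i)=P^{\cA'}(W_i)\le P^{\cA'}(W_{i+1})=(W_{i+1})_{\fl'}\le S.
\]
The minimality of $\fl$ gives $\fl\subset\fl'$. Hence $(W_{i+1})_{\fl'}=W_{i+1}$, so $S=W_{i+1}$ and $\df(W_i)=\df(W_{i+1})$. This holds for all $i$, so $\df(W_\fl)=\df(U_\fl)$ and equality holds throughout \eqref{eq:lower}.
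\end{proof}

\section{Proof of Theorem~\ref{thm:simple} and its corollaries}

If $\mathbf G$ is $\Q$-almost simple, the only rational ideals are $0$ and $\fg$. Theorem~\ref{thm:simple} is thus a special case of Theorem~\ref{thm:general}. Its hypotheses are unchanged when $a$ is replaced by $a^{-1}$. Since $J(U)=J(U^-)$ and $h_\mu(a)=h_\mu(a^{-1})$, Corollary~\ref{cor:symmetry} follows.

\begin{proof}[Proof of Corollary~\ref{cor:KY}]
Cut off the generator of the flow $a^t$ outside a neighborhood of $\bigcup_{0\le t\le1}a^t\supp\mu$, and double a compact domain containing its support. In this way $\mu$ becomes an ergodic measure of a smooth diffeomorphism of a closed manifold.

Let $\chi_1<\dots<\chi_p$ be the distinct values among the $\lambda_i$. Let $U_i$ be the admissible group corresponding to the exponents which are at least $\chi_i$, and put $U_{p+1}=\{1\}$. The local strong unstable manifolds are pieces of $U_i$-orbits. By the theorem of Ledrappier and Young \cite{LY}, the unstable conditional measures are exact dimensional, of dimension
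\[
\sum_{i=1}^p\frac{D_\mu(U_i)-D_\mu(U_{i+1})}{\chi_i}.
\]
Theorem~\ref{thm:simple} gives $h_\mu(a)-D_\mu(U_i)=\min\{h_\mu(a),J(U)-J(U_i)\}$, and substituting yields the stated value. The same computation applies to $a^{-1}$, which has the same exponents and the same entropy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigidity}]
Let $\delta=J(U)-h_\mu(a)$ and $J_i=J(W_i)>0$. By Theorem~\ref{thm:simple} the hypothesis reads
\[
J_1+J_2-\delta=\max\{0,J_1-\delta\}+\max\{0,J_2-\delta\}>0.
\]
This is possible only if $\delta=0$. A measure with $h_\mu(a)=J(U)$ is $U$-invariant by \cite[\S9]{MT} (see also \cite[Thm.~7.9]{EL10}). The same holds for $U^-$.

The groups $U$ and $U^-$ generate a noncompact normal subgroup $H$ of $G^\circ$. If $\Gamma$ is a lattice, it is irreducible because $\mathbf G$ is $\Q$-almost simple. The product of $H$ with the stabilizer in $G^\circ$ of any point is then dense in $G^\circ$, so every $H$-invariant measure is $G^\circ$-invariant. As $a\in G^\circ$ and $\mu$ is ergodic, $\mu$ lives on one component of $X$.
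\end{proof}

We end with a version that does not need condition (H). It applies in particular to singular elements acting on $\SL(n,\R)/\SL(n,\Z)$.

\begin{Theorem}\label{thm:singular}
Suppose that $\fg$ is a simple real Lie algebra. Suppose that the leafwise measures of $\mu$ along $U$ and along $U^-$ are not supported on proper admissible subgroups. Then \eqref{eq:main} holds for every admissible $W$.
\end{Theorem}

The assumption on $\mu$ holds whenever $h_\mu(a)>J(U)-\lambda$, since $h_\mu(a)\le J(P(U))$ and similarly for $U^-$.

\begin{proof}
Section~\ref{sec:general} uses (H) and Zariski density only through Proposition~\ref{prop:U}. So it suffices to show that $P^\cA(U)$ is either trivial or equal to $U$, for every invariant $\cA$. If not, then $\fh\ne0$ and $\fn\ne\fg$.

Call an $a$-invariant subspace $V\subset\fg$ \emph{approximable} if the following holds for a.e.\ $x$. For every $\epsilon>0$ there are arbitrarily large integers $T$ for which some nonzero $x$-integral vector of norm at most $e^{\epsilon T}$ lies within $e^{-T}$ of $V$. This condition on $x$ is $a$-invariant. Lemma~\ref{lem:approx} did not use (H), and together with ergodicity it shows that $\fn$ is approximable.

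We claim that if $V$ is approximable, then so is $V'=\bigcap_{u\in U}\Ad(u)V$. On the atom $[x]_\xi$, each $x$-integral vector $Z$ defines a leaf polynomial $f_Z(ux)=\Ad(u)Z\bmod V$. There are $e^{O(\epsilon T)}$ vectors $Z$ of norm $O(e^{\epsilon T})$. Put $n=\lfloor T/(2\Lambda)\rfloor$. If $\epsilon$ is small, Lemma~\ref{lem:noncon} with trivial $\cA$ and Borel--Cantelli show that, for a.e.\ $y=ux$ in the atom and all large $T$, all these $Z$ satisfy $\epsilon_0\|f_Z\|_{y,n}\le|f_Z(y)|$. So $|f_Z(y)|\le e^{-T}$ implies $\|f_Z\|_{y,0}\ll e^{-T/2}$. This means that the $y$-integral vector $\Ad(u)Z$ is within $O(e^{-T/2})$ of $V'$, which proves the claim.

The same holds with $U^-$ in place of $U$. Starting from $\fn$ and alternating the two operations, we reach a proper approximable subspace invariant under both $U$ and $U^-$. It is zero because $\fg$ is simple. But the zero subspace is not approximable, since lattices are discrete.
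\end{proof}

\end{document}
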